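\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Assumption}{Assumption}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\BR}{\underline{\mathsf{R}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
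\DeclareMathOperator{\wid}{wd}

\title{Robust subgaussian estimation of a mean vector\\ is as hard as matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of arithmetic operations needed to estimate a mean vector in $\bR^d$, from $N$ observations with covariance matrix $\Sigma$, at the subgaussian rate
\[
\sqrt{\frac{\Tr(\Sigma)}{N}}+\sqrt{\frac{\norm{\Sigma}_{op}L}{N}}
\]
with probability $1-e^{-L}$. Nearly linear time algorithms are known if their internal randomness may fail with constant probability. Whether nearly linear time is possible at every confidence level has remained open. We prove that the problem is as hard as matrix multiplication in two settings: for all algorithms made of arithmetic operations and comparisons, when the Euclidean norm is specified by a matrix in the input, and for all coordinate-free algorithms, when it is the standard one. For $d\asymp L\asymp N$ the optimal running time is $N^{\omega+o(1)}$, where $\omega$ is the exponent of matrix multiplication. This holds without outliers, and even if a factor $N^{o(1)}$ is lost in the rate. Coordinate-free algorithms achieve almost linear time in every dimension exactly when $L\le N^{1/(\omega-1)+o(1)}$. Deterministic estimators that tolerate a constant fraction of outliers need matrix multiplication time already at constant confidence.
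\end{abstract}

\noindent\textbf{AMS subject classification:} 62F35, 68Q17\\
\textbf{Keywords:} Robustness, heavy-tailed data, lower bounds, algebraic complexity.

\section{Introduction on the cost of robust mean estimation}
\label{sec:intro}

The empirical mean of $N$ vectors of $\bR^d$ is computed in $Nd$ operations, but one outlier ruins it and its deviations are large under heavy tails. Two lines of work, one in statistics and one in computer science, have produced estimators without these defects. Both have then tried to make them as cheap as the empirical mean. This paper is about the extent to which that can be done.

For a distribution with mean $\mu$ and covariance matrix $\Sigma$, put
\begin{equation}\label{eq:rate}
r_K=\sqrt{\frac{\Tr(\Sigma)}{N}}+\sqrt{\frac{\norm{\Sigma}_{op}K}{N}}.
\end{equation}
Lugosi and Mendelson \cite{LM} showed that $\mu$ can be estimated within $\cO(r_L)$ with probability $1-e^{-L}$, as if the data were Gaussian. Hopkins \cite{Hopkins} achieved this in polynomial time, and Cherapanamjeri, Flammarion and Bartlett \cite{CFB} lowered the degree of the polynomial. For data containing outliers, Cheng, Diakonikolas and Ge \cite{CDG} and Dong, Hopkins and Li \cite{DHL} gave randomized algorithms that run in nearly linear time at constant confidence. Depersin and Lecu\'e treated both problems at once.

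\begin{Theorem}[Theorem~2 in \cite{DL}]\label{theo:DL}
Suppose that the sample contains at most $K/300$ outliers, where $K\le N$, and let $u\ge1$. There is an algorithm running in time $\tilde\cO(Nd+uKd)$ whose error is $\cO(r_K)$ with probability at least $1-e^{-K/180000}-10^{-u}$.
\end{Theorem}

The term $10^{-u}$ comes from the random choices of the algorithm. To reach confidence $1-e^{-L}$ one needs both $u$ and $K$ to be at least of order $L$. The running time is then $\tilde\cO(Nd+L^2d)$ at best, which is nearly linear only up to $L\approx\sqrt N$. Lei, Luh, Venkat and Zhang \cite{LLVZ} obtained the same bound by a spectral method and asked for a truly linear time algorithm. The connection between outliers and heavy tails was then clarified in \cite{DKP,HLZ}, and Rubtsov \cite{Rubtsov} recently obtained sharp constants in time $\tilde\cO(Nd+Ld^{\omega})$ when $d=o(L)$ and $L=o(N)$. Here $\omega$ is the exponent of matrix multiplication. None of these running times is nearly linear for all $L$ and $d$.

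We know of no superlinear lower bound on the running time for this problem. Many problems of linear algebra are as hard as matrix multiplication, but the known reductions need exact \cite{BS,BKL} or very accurate \cite{MNSUW} answers, whereas an estimator only has to be right up to a constant factor. Lower bounds on the number of matrix--vector products, such as \cite{SER}, do not bound the running time, since many products can be computed together faster than one by one. A further difficulty is that the problem is easy at constant confidence, so a proof has to exploit events of exponentially small probability. The related gap between randomized and deterministic approximation of the operator norm is raised in \cite{BDMRSW}.

The aim of this work is to show that the price of high confidence is one matrix multiplication. Our results are stated in terms of $\omega$, and no proof depends on its value. It is known that $\omega\le9/4$ \cite{OAI1}. A later preprint, which we have not checked, announces that $\omega=9/4$ \cite{OAI2}. Granting only $\omega>2$, the question of \cite{LLVZ} has a negative answer in the two settings of Section~\ref{sec:main}. We work under the following assumption.

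\begin{Assumption}\label{assum}
The data $X_1,\dots,X_N$ are obtained from an i.i.d.\ sample with mean $\mu$ and covariance matrix $\Sigma$ by replacing at most $J$ points. The replacement may depend on the sample, but not on the random seed of the algorithm.
\end{Assumption}

The case $J=0$ is the heavy-tailed problem. Throughout, $L\ge1$ is an integer,
\[
K=\max(J,L)\le N\qquad\text{and}\qquad D=\min(K,d).
\]
The letters $c,C$ denote positive absolute constants, and $\tilde\cO$ hides logarithmic factors.

Section~\ref{sec:main} describes the models of computation and states the results. Section~\ref{sec:reduction} turns an estimator into a test for a rank one spike. Section~\ref{sec:width} proves the Gaussian inequality on which the lower bound rests, and Section~\ref{sec:lower} deduces the lower bound. Section~\ref{sec:upper} gives a matching algorithm. Section~\ref{sec:further} treats deterministic algorithms and algorithms based on inner products.

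\section{Models of computation and main results}
\label{sec:main}

An \emph{algorithm} is a finite computation tree over $\bR$ \cite[Chapter~4]{BCS}. Each node either applies one of $+,-,\times,/$ to inputs, real constants or earlier results, or branches on the sign of such a value. Division by zero never occurs. The tree may also read a \emph{seed}, which is a vector of random real numbers with an arbitrary law. The tree may depend on $N,d,J,L$ in any way. Its \emph{running time} $T$ is its depth plus $Nd$, the cost of reading the data. Once the seed is fixed, every value computed along a path is a rational function of the input.

\medskip
\noindent\textbf{Setting A (given norm, any algorithm).} The input consists of the data and an invertible $d\times d$ matrix $\Pi$. The error is $\norm{\Pi(\hat\mu-\mu)}_2$, and $\Sigma$ is replaced by $\Pi\Sigma\Pi^\top$ in \eqref{eq:rate}. This is estimation in a given Mahalanobis norm. No restriction is put on the algorithm.

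\medskip
\noindent\textbf{Setting B (standard norm, coordinate-free algorithm).} The error is $\norm{\hat\mu-\mu}_2$. For each seed and along each path, the rational functions which are tested or used as divisors are invariant under $(X_i)_i\mapsto(OX_i)_i$ for all orthogonal matrices $O$, and the output is equivariant. All other values are unrestricted. The algorithm may thus combine individual coordinates in any way, as fast matrix multiplication does, provided that its decisions depend only on the geometry of the data.

\medskip
For $\kappa\ge1$, an algorithm is \emph{$\kappa$-accurate at $(J,L)$} if, whenever Assumption~\ref{assum} holds, its error is at most $\kappa r_K$ with probability at least $1-e^{-L}$ over the data and the seed.

Let $\MM(n_1,n_2,n_3)$ be the number of ring operations needed to multiply an $n_1\times n_2$ matrix by an $n_2\times n_3$ matrix, maximized over the orderings of the three dimensions. The \emph{rank} of a bilinear map $(U,V)\mapsto b(U,V)$ is the least number of products of a linear form in $U$ and a linear form in $V$ whose span contains all coordinates of $b$. Its \emph{border rank} is the least $k$ such that $b$ is a limit of maps of rank at most $k$. We write $\BR(n_1,n_2,n_3)$ for the border rank of matrix multiplication. When the dimensions are of the order of fixed powers of $N$, the quantities $\MM$ and $\BR$ agree up to a factor $N^{o(1)}$, and for square matrices of size $N$ both equal $N^{\omega+o(1)}$; see \cite[Chapter~15]{BCS} and \cite{LR}. Our main result is the following.

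\begin{Theorem}\label{theo:lower}
The running time of an algorithm which is $\kappa$-accurate at $(J,L)$ satisfies
\begin{align*}
T&\ge\frac{c}{\kappa^5\log(2K)}\cdot\frac{L}{K}\cdot\BR(K,d,D)&&\text{in Setting A,}\\
T&\ge\frac{c}{\kappa^5\log(2K)}\cdot\frac{\min(L,D)}{D}\cdot\BR(D,d,D)&&\text{in Setting B.}
\end{align*}
\end{Theorem}

The next result shows that these bounds can be attained. Its proof assembles known filtering techniques so that almost all the work consists of matrix products.

\begin{Theorem}\label{theo:upper}
Let $K\le cN$ and $\ell=\min(L,d)$. There are algorithms which are $C$-accurate at $(J,L)$ and run in time
\[
\cO(Nd)+\tilde\cO\big(\MM(K+d,d,\ell)\big)\ \text{ in Setting A,}\qquad
\cO(Nd)+\tilde\cO\big(\MM(K,d,\ell)\big)\ \text{ in Setting B.}
\]
They use no knowledge of $\Sigma$, and they are deterministic when $L\ge D$.
\end{Theorem}

At constant confidence both running times are nearly linear in the size of the input. In particular, the hardness of Setting~A does not come from having to apply $\Pi$ to the data. When $J\le L$ we have $K=L$, and the two theorems meet.

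\begin{Corollary}\label{coro:tight}
Let $J\le L\le cN$, let $L$ and $d$ be of the order of fixed powers of $N$, and let $C\le\kappa\le N^{o(1)}$. Up to a factor $N^{o(1)}$, the optimal running time of a $\kappa$-accurate algorithm is
\[
Nd+\MM(L,d,d)\ \text{ in Setting A if }d\le L,\qquad Nd+\MM(L,d,L)\ \text{ in Setting B if }L\le d.
\]
In particular:
\begin{enumerate}
\item If $d\asymp L\asymp N$, the optimal running time is $N^{\omega+o(1)}$ in both settings.
\item If $L\asymp N^a$, then time $dN^{1+o(1)}$ is achievable in Setting B for all $d$ if and only if $a\le1/(\omega-1)$.
\end{enumerate}
\end{Corollary}

For the last claim, cutting matrices into square blocks gives $\MM(L,d,\ell)\le dL^{\omega-1+o(1)}$, and the choice $d=L$ gives the converse. The threshold $\sqrt N$ of Theorem~\ref{theo:DL} is the one that corresponds to schoolbook multiplication. With $\omega=9/4$ the threshold is $N^{4/5}$, and the running time in the first claim is $(Nd)^{9/8+o(1)}$.

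\begin{Remark}[Scope]
For the standard norm some restriction on the trees is unavoidable. After pruning, centering and rescaling, a tree of exponential size can read the leading digits of all coordinates in nearly linear depth and have the answer stored in its leaves. Setting~B excludes this by symmetry. It also excludes coordinate-wise medians and random projections of $\bR^d$, which Theorem~\ref{theo:upper} does without. Setting~A allows all of these, and its hard instances have a very ill-conditioned $\Pi$. Our bounds concern exact arithmetic, and we make no claim on bit complexity. When $1\ll L\ll J$, Theorems~\ref{theo:lower} and~\ref{theo:upper} do not match in general.
\end{Remark}

The proof of Theorem~\ref{theo:lower} goes through a quantity that we call the \emph{width} of a family of polynomials; it is essentially the rank of their Hessians. An accurate estimator detects a rank one spike in a Gaussian matrix, and misses it with exponentially small probability. Polynomials of small width cannot do this, whatever their degrees. Finally, a circuit for polynomials of large width can be differentiated into a circuit that multiplies matrices.

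\section{From estimation to the detection of a spike}
\label{sec:reduction}

Fix an algorithm which is $\kappa$-accurate at $(J,L)$, and integers $1\le m\le n\le K$. Put
\begin{equation}\label{eq:param}
\lambda^2=C_0\kappa^2\log(2\kappa),\qquad\Lambda=\log(e\lambda^2),\qquad\eps=\frac{K}{16N\Lambda},\qquad\rho=16\kappa\sqrt{\frac KN}.
\end{equation}
The absolute constant $C_0$ is chosen so large that $\lambda^2>2^{20}\kappa^2\Lambda$. Note that $\eps\le1/16$ and $\lambda^4\Lambda\le C\kappa^5$.

A matrix $W\in\bR^{n\times d}$ is \emph{flat} if $\norm{W}_{op}\le5\sqrt n$ and $\norm W_F\le5\sqrt{nm}$. A matrix is \emph{spiked} if it equals $W+\xi v^\top$, where $W$ is flat, $v$ is a unit vector, and
\begin{equation}\label{eq:xi}
\xi_i=\frac{\lambda}{\sqrt\eps}\,(\mathbf 1_{i\in S}-\eps)\quad\text{for some }S\subset[n]\text{ with }\ \frac{\eps n}2\le|S|\le2\eps n.
\end{equation}
Let $Z\in\bR^{n\times d}$ have rows $z_1,\dots,z_n$ with average $\bar z$. The \emph{test} draws $N$ rows uniformly with replacement, runs the algorithm on them, and accepts if $\norm{\hat\mu-\bar z}_2^2\le\rho^2$. In Setting~A the test is given $\Pi$ and the points $\Pi^{-1}z_i$, and $\hat\mu$ stands for $\Pi$ times the output of the algorithm. The following proposition is the only place where the statistical guarantee is used.

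\begin{Proposition}\label{prop:test}
The test accepts every flat matrix with probability at least $1/2$, and every spiked matrix with probability at most $2e^{-L/\Lambda}$.
\end{Proposition}

\begin{proof}
If $\norm\Sigma_{op}\le64$ and $\Tr(\Sigma)\le64m$, then $\kappa r_K\le\rho$. For a flat matrix, this applies to the uniform distribution on the rows, whose mean is $\bar z$. The first claim follows.

Let $Z=W+\xi v^\top$ be spiked and let $f=|S|/n\le1/8$. Put $\beta=0$ if $K=J$, and $\beta=\lambda^{-2}$ otherwise. Let $\nu=1-f+\beta f\in[7/8,1]$. Define a probability vector by $p_i=1/(n\nu)$ for $i\notin S$ and $p_i=\beta/(n\nu)$ for $i\in S$. Let $\mu$ and $\Sigma$ be the mean and covariance matrix of $P=\sum_ip_i\delta_{z_i}$. Taking second moments around $-\lambda\sqrt\eps\,v$, we get
\[
\Sigma\preceq\frac{16}{7n}W^\top W+\frac{2\lambda^2}{\eps}\,p(S)\,vv^\top\preceq\frac{16}{7n}W^\top W+\frac{32}7vv^\top .
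\]
Hence $\norm\Sigma_{op}\le64$ and $\Tr(\Sigma)\le64m$.

Next, let $a_i=1/n-p_i$. We have $\sum_ia_i=0$, $\sum_{i\in S}a_i\ge f/2\ge\eps/4$, and $\norm a_2^2\le f/n+(8f/7)^2/n\le4\eps/n$. Therefore
\[
\norm{\bar z-\mu}_2=\norm{Z^\top a}_2\ge\frac{\lambda\sqrt\eps}4-10\sqrt\eps\ge\frac{\lambda\sqrt\eps}{8}>2\rho .
\]
So the test can accept only if $\norm{\hat\mu-\mu}_2>\rho$.

Let $k=K/\Lambda$. The number of draws in $S$ is binomial with mean at most $k/8$. It exceeds $k$ with probability at most $(e/8)^k\le e^{-k}\le e^{-L/\Lambda}$. It remains to bound the probability that there are at most $k$ such draws and that $\norm{\hat\mu-\mu}_2>\rho$.

If $K=J$, replacing each draw in $S$ by a fresh draw outside $S$ gives an i.i.d.\ sample from $P$. The data differ from it in at most $k\le J$ points, so the probability is at most $e^{-L}$. Otherwise $K=L$. A sequence of indices with at most $k$ terms in $S$ is at most $\lambda^{2k}$ times more likely under the uniform law than under $p$. The guarantee for i.i.d.\ samples from $P$ then bounds the probability by $\lambda^{2k}e^{-L}=e^{-L/\Lambda}$.
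\end{proof}

\section{Polynomials of small width miss the spike}
\label{sec:width}

Let $E$ be a Euclidean space and $\Phi:E\to\bR^k$ a polynomial map. For $y\in\bR^k$ define
\[
\Xi_y(x)=\big(\nabla\inr{y,\Phi}(x),\ \Phi(x)\big)\in E\times\bR^k,\qquad\wid(\Phi)=\max_{x,y}\ \rank\Xi_y'(x),
\]
where $\Xi_y'(x)$ is the differential in $x$. We call $\wid(\Phi)$ the \emph{width} of $\Phi$. It is unchanged by invertible affine changes of the variable $x$.

\begin{Proposition}\label{prop:gauss}
Let $\gamma$ be a standard Gaussian vector of $E$. Let $\theta$ be an independent centered random vector with $\E\inr{a,\theta}^2\le\sigma^2\norm a^2$ for all $a\in E$. If $\cC$ is the preimage of a Borel set under a polynomial map $\Phi$, then
\[
\bP[\gamma+\theta\in\cC]\ge\exp\big(-\sigma^2\wid(\Phi)/2\big)\,\bP[\gamma\in\cC].
\]
\end{Proposition}

Neither the degree of $\Phi$ nor the number of its components appears in this bound. For the proof we move each point in the direction of $\theta$ inside a level set of $\Phi$. The next lemma shows that this can be done without changing volumes. Its ingredients are classical in the study of degenerate Hessians \cite{GN,HN}, and we give a full proof.

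\begin{Lemma}\label{lem:shear}
Let $F$ be a polynomial on a Euclidean space, with Hessian $\cH(z)$, and let $\cN(z)=\ker\cH(z)$. Let $\Omega$ be an open set of full measure on which $\cH$ has maximal rank.
\begin{enumerate}
\item For $z\in\Omega$, the gradient $\nabla F$ is constant on $z+\cN(z)$.
\item Let $h$ be a smooth vector field on $\Omega$ such that $h(z)$ belongs to $\cN(z)$ and depends only on the subspace $\cN(z)$. Then $\int_\Omega g(z+h(z))\,dz\le\int g(z)\,dz$ for every Borel function $g\ge0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By the constant rank theorem, $\nabla F$ is a submersion from a neighborhood of $z\in\Omega$ onto a submanifold. The tangent space of this submanifold at $\nabla F(z')$ is the image of $\cH(z')$, which equals $\cN(z')^\perp$ by symmetry. Thus $\cN(z')$ is constant along the local fiber through $z$. Since $\cN(z')$ is also the tangent space to that fiber, the fiber is an open subset of $z+\cN(z)$ near $z$. As $\nabla F$ is polynomial, the first claim follows.

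Differentiating along $z+\cN(z)$ shows that $\cN(z')\supset\cN(z)$ for all $z'\in z+\cN(z)$. If moreover $z'\in\Omega$, the two kernels are equal and $h(z')=h(z)$. In particular, the differential $h'(z)$ vanishes on $\cN(z)$. In the decomposition $\cN(z)^\perp\oplus\cN(z)$ we may therefore write, for $t\in\bR$,
\[
h'(z)=\begin{pmatrix}A&0\\ *&0\end{pmatrix},\qquad\cH(z+th(z))=\begin{pmatrix}H_t&0\\0&0\end{pmatrix},\qquad\det H_0\neq0 .
\]
The identity $\nabla F(z+th(z))=\nabla F(z)$ holds on $\Omega$. Differentiating it in $z$ gives $H_t(I+tA)=H_0$. So $\det H_t$ and $\det(I+tA)$ are polynomials in $t$ whose product is a nonzero constant. Both are then constant, and $\det(I+h'(z))=\det(I+A)=1$.

Hence $\Psi(z)=z+h(z)$ is a local diffeomorphism with Jacobian $1$, and the open set $\Omega\cap\Psi^{-1}(\Omega)$ has full measure. On this set $z=\Psi(z)-h(\Psi(z))$, so $\Psi$ is injective. The second claim follows by a change of variables.
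\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
Consider $F(x,y)=\inr{y,\Phi(x)}$ on $E\times\bR^k$, so that $\nabla F(x,y)=\Xi_y(x)$. Let $\Omega$ be the set of $z=(x,y)$ at which both $\cH(z)$ and $\Xi'_y(x)$ have maximal rank. Its complement is a proper algebraic set. The subspace
\[
V(z)=\ker\Xi'_y(x)=\{v\in E:(v,0)\in\cN(z)\}
\]
depends only on $\cN(z)$. The orthogonal projection $Q_z$ onto $V(z)^\perp$ is smooth on $\Omega$ and has rank $\wid(\Phi)$.

Fix a value $\theta_0$ of $\theta$ and put $h(z)=(\theta_0-Q_z\theta_0,0)$. Since $\Phi$ is a component of $\nabla F$, the first part of Lemma~\ref{lem:shear} shows that $x+\theta_0-Q_z\theta_0\in\cC$ if and only if $x\in\cC$. Let $\varphi$ denote standard Gaussian densities. We apply the second part to $g(x,y)=\mathbf 1_\cC(x)\varphi(x-\theta_0)\varphi(y)$ and obtain
\begin{align*}
\bP[\gamma+\theta_0\in\cC]&\ge\int_\Omega\mathbf 1_\cC(x)\,\varphi(x-Q_z\theta_0)\varphi(y)\,dz\\
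&=\int_\Omega\mathbf 1_\cC(x)\exp\Big(\inr{Q_zx,\theta_0}-\tfrac12\norm{Q_z\theta_0}^2\Big)\varphi(x)\varphi(y)\,dz .
\end{align*}
We now integrate with respect to the law of $\theta$. For each $z$ we have $\E\inr{Q_zx,\theta}=0$ and $\E\norm{Q_z\theta}^2\le\sigma^2\wid(\Phi)$. Jensen's inequality concludes the proof.
\end{proof}

\section{Width and matrix multiplication: proof of Theorem~\ref{theo:lower}}
\label{sec:lower}

We say that a family $f=(f_j)$ of polynomials has \emph{cost} at most $s$ if it can be computed with $s$ multiplications and any number of affine combinations with constant coefficients. Its degrees are then at most $2^s$. We use two standard facts.

\begin{itemize}
\item[(F1)] For a fixed vector $y$, the family $(\nabla\inr{y,f},f)$ has cost at most $4s$. Indeed, by the theorem of Baur and Strassen \cite{BS}, the gradient of a polynomial of cost $s$ has cost at most $3s$.
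\item[(F2)] If the variables form two groups $U,V$, the part of $f$ which is bilinear in $(U,V)$ has rank at most $2s$. Indeed, by induction, the quadratic part of every computed polynomial lies in the span of the $s$ products of the linear parts of the factors. The bilinear part of each such product has rank at most $2$.
\end{itemize}

We also need the fact that any $q$ independent linear forms in the entries of a product $UV$ carry a proportional share of its complexity.

\begin{Lemma}\label{lem:cover}
Let $\cL$ be a linear map of rank $q$ on $\bR^{n\times m}$. Suppose that $(U,V)\mapsto\cL(UV)$, for $U\in\bR^{n\times d'}$ and $V\in\bR^{d'\times m}$, has border rank at most $b$. Then
\[
q\,\BR(n,d',m)\le2b\,nm\log(2nm).
\]
\end{Lemma}

\begin{proof}
Assume $q\ge1$. Let $\cL_i(Y)=\cL(O_iYO_i')$, where $O_i,O_i'$ are independent Haar orthogonal matrices. Each map $(U,V)\mapsto\cL_i(UV)$ has border rank at most $b$. The orthogonal projection $P_i$ onto $(\ker\cL_i)^\perp$ has expectation $\frac q{nm}I$, because averaging a matrix over orthogonal conjugations gives a multiple of the identity, in each of the two tensor factors. For a fixed subspace $\mathcal F$ with projection $P_{\mathcal F}$,
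\[
\dim\mathcal F-\dim(\mathcal F\cap\ker\cL_i)=\rank(P_{\mathcal F}P_iP_{\mathcal F})\ge\Tr(P_{\mathcal F}P_i),
\]
and the right-hand side has expectation $\frac q{nm}\dim\mathcal F$. So for $k=\lceil\frac{nm}q\log(2nm)\rceil$, the common kernel of $\cL_1,\dots,\cL_k$ has expected dimension at most $1/2$. It is trivial for some choice of the $O_i,O_i'$. Then $UV$ is a linear function of $(\cL_i(UV))_{i\le k}$, whence $\BR(n,d',m)\le kb$.
\end{proof}

\subsection*{The part of the proof common to both settings}

Put $m=\lfloor D/2\rfloor$ and $d'=d-m$. In Setting~A put $n=\lfloor K/2\rfloor$ and $L_0=L$. In Setting~B put $n=m$ and $L_0=\min(L,D)$. Since $\BR(n_1,n_2,n_3)\le n_1n_2n_3$, the lower bound to be proved is at most $2cL_0Dd/\kappa^5$. As $T\ge Nd$, we may assume that
\begin{equation}\label{eq:regime}
L_0D\ge C_1\kappa^5N
\end{equation}
for a large absolute constant $C_1$. Both $L_0$ and $D$ are at most $N$, so both are at least $C_1\kappa^5$. It follows that
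\begin{equation}\label{eq:regime2}
\eps n\ge\frac{L_0D}{48N\Lambda}\ge\lambda^2\qquad\text{and}\qquad2\log9\le\frac{L_0}{\Lambda}\le2n.
\end{equation}

Let $S$ contain each index independently with probability $\eps$. The coordinates of $\xi$ in \eqref{eq:xi} are then independent and centered, with variance at most $\lambda^2$. From now on we condition on $\eps n/2\le|S|\le2\eps n$. This event has probability at least $1/2$ by Chebyshev's inequality, so conditioning at most doubles second moments.

The \emph{seed of the test} consists of the seed of the algorithm and the $N$ sampled indices. Once it is fixed, the test is a finite tree. Its depth is $\cO(T)$ on the instances below, because its last step takes $\cO(nd)$ operations. Along a path, write each value as a fraction of two polynomials, using the usual formulas without simplification. Each operation takes at most three multiplications, and the sign of a fraction is that of the product of its two terms. The inputs following a given path are therefore described by the signs of a family $f$ of polynomials of cost at most $s$, where $s=\cO(T)$ depends neither on the path nor on the seed.

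In each setting we construct a Euclidean space $E$, a centered vector $\theta$ as in Proposition~\ref{prop:gauss} with $\sigma^2=4\lambda^4/m$, and a set $\cA\subset E$ depending on the seed of the test, with the following properties.
\begin{itemize}
\item[(P1)] $\bP[\gamma\in\cA]\ge1/3$ and $\bP[\gamma+\theta\in\cA]\le3e^{-L_0/\Lambda}$, where $\gamma$, $\theta$ and the seed are independent.
\item[(P2)] For almost every seed, $\cA$ is a finite disjoint union of sets, each defined by the signs of a polynomial map of width at most
\[
q:=\frac{16\,s\,nm\log(2nm)}{\BR(n,d',m)}.
\]
\end{itemize}
These properties imply the theorem. Indeed, we apply Proposition~\ref{prop:gauss} to each set of the union, sum, and average over the seed. This gives $3e^{-L_0/\Lambda}\ge e^{-\sigma^2q/2}/3$, so by \eqref{eq:regime2}
\begin{equation}\label{eq:q}
q\ge\frac{L_0}{\sigma^2\Lambda}\ge\frac{cL_0m}{\kappa^5}.
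\end{equation}
By the definition of $q$,
\[
T\ge\frac{c}{\kappa^5\log(2K)}\cdot\frac{L_0}n\cdot\BR(n,d',m).
\]
Finally, $\BR$ is monotone and $\BR(3n,3d',3m)\le27\,\BR(n,d',m)$, which gives both claims.

In both constructions $\gamma$ is either an $n\times m$ matrix with independent standard Gaussian entries or the symmetric part of such a matrix. By \cite[Theorem~II.13]{DS},
\begin{equation}\label{eq:norm}
\bP\big[\norm\gamma_{op}>4\sqrt n\big]\le e^{-2n}.
\end{equation}

\subsection*{The construction in Setting B}

Since all divisors are invariant, an induction along the path shows that all denominators are invariant polynomials. All tested values are invariant, including the last one. So the family $f$ attached to a path is invariant under $Z\mapsto ZO$. By the first fundamental theorem for the orthogonal group, $f(Z)=\Phi(ZZ^\top)$ for a polynomial map $\Phi$ on symmetric $n\times n$ matrices. It is unique because $d\ge n$.

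Let $E$ be the space of these matrices, with the Frobenius norm, and put $G(x)=8nI+\sqrt n\,x$. Let $\cA$ be the set of $x\in E$ such that $\Phi(G(x))$ has the signs prescribed by some accepting path. Distinct paths prescribe different signs at the node where they part, so the union is disjoint. If $ZZ^\top=G(x)$, the test accepts $Z$ exactly when $x\in\cA$.

\emph{Proof of (P1).} Let $\Theta=\xi\xi^\top-\diag(\xi_i^2)$. For $a\in E$ we have $\E\inr{a,\Theta}^2\le2\cdot4\lambda^4\sum_{i<j}a_{ij}^2\le4\lambda^4\norm a_F^2$. Consequently $\norm{\E\Theta}_F\le2\lambda^2$, and $\theta=(\Theta-\E\Theta)/\sqrt n$ has the required variance.

Suppose that $\norm\gamma_{op}\le4\sqrt n$. Then $4nI\preceq G(\gamma)\preceq12nI$, so $G(\gamma)=ZZ^\top$ for the flat matrix $Z=(G(\gamma)^{1/2},0)$. Moreover
\[
G(\gamma+\theta)=G_0+\xi\xi^\top,\qquad G_0=G(\gamma)-\diag(\xi_i^2)-\E\Theta .
\]
By \eqref{eq:regime2}, $\xi_i^2\le\lambda^2/\eps\le n$ and $2\lambda^2\le n$. Hence $2nI\preceq G_0\preceq13nI$, and $G(\gamma+\theta)=ZZ^\top$ for the spiked matrix $Z=(G_0^{1/2},\xi,0)$. Property (P1) now follows from Proposition~\ref{prop:test}, \eqref{eq:regime2} and \eqref{eq:norm}.

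\emph{Proof of (P2).} Fix a path, a vector $y$ and a positive definite matrix $G$. Write $Z=(Y,B)$ with $Y\in\bR^{n\times n}$ and $B\in\bR^{n\times d'}$. Then
\[
\nabla_Y\inr{y,f}(Y,B)=2\,\big[\nabla\inr{y,\Phi}(YY^\top+BB^\top)\big]\,Y .
\]
We fix $Y=G^{1/2}$, which is a constant invertible matrix. By (F1), the map $B\mapsto\Xi_y(G+BB^\top)$ has cost at most $4s$. After the substitution $B=U+V^\top$, its bilinear part is
\[
(U,V)\mapsto\Xi'_y(G)\big[UV+(UV)^\top\big].
\]
This map has rank at most $8s$ by (F2). It has the form $\cL(UV)$ with $\rank\cL=\rank\Xi'_y(G)$, so Lemma~\ref{lem:cover} gives $\rank\Xi'_y(G)\le q$. Minors are polynomials, so this bound extends from positive definite matrices to all of $E$. Thus $\wid(\Phi)\le q$.

\subsection*{The construction in Setting A}

The algorithm now has no symmetry, and we force one upon it. We hide the matrix of interest under a very large product $AB$, as in the verification problem of Freivalds \cite{Freivalds}. We then pass to leading coefficients, a usual device in algebraic complexity (see \cite{BCS,Andrews}).

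Let $E=\bR^{n\times m}$ and $\theta=\xi v^\top$, where $v$ is uniform on the unit sphere of $\bR^m$ and independent of $\xi$. Then $\theta$ is centered and $\E\inr{a,\theta}^2\le2\lambda^2\norm a_F^2/m\le\sigma^2\norm a_F^2$. For $x\in E$, $A\in\bR^{n\times d'}$, $B\in\bR^{d'\times m}$ and $\eta>0$, we give the test the rows of $(Y,A)$ and the matrix $\Pi$, where
\[
Y=x+AB,\qquad\Pi=\begin{pmatrix}I_m&-B^\top\\0&\eta I_{d'}\end{pmatrix}.
\]
The images of these rows under $\Pi$ are the rows of $Z=(x,\eta A)$.

Fix the seed of the test, and let $f_j(Y,A,B,\eta)$ be a polynomial tested at some node. Expand
\[
g_j(x,A,B,\eta):=f_j(x+AB,A,B,\eta)=\sum_{a,b}\eta^a\,g_{j,a,b}(x,A,B),
\]
where $g_{j,a,b}$ is homogeneous of degree $b$ in $(A,B)$. Let $p=2^{s+2}$, which exceeds the degree of $g_j$. If $g_j\ne0$, a unique nonzero term maximizes $b-pa$. We call the maximum $e_j$ and, for this term, we put $\phi_j(x)=g_{j,a,b}(x,A_0,B_0)$. For almost every $(A_0,B_0)$, none of these finitely many polynomials $\phi_j$ is zero. By Fubini's theorem we can fix $(A_0,B_0)$ so that this holds for almost every seed. If $g_j=0$, put $\phi_j=0$ and $e_j=0$. In both cases
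\begin{equation}\label{eq:limit}
t^{-e_j}g_j(x,\ tA_0+U,\ tB_0+V,\ t^{-p})\longrightarrow\phi_j(x)\qquad\text{as }t\to\infty,
\end{equation}
coefficientwise as polynomials in $(x,U,V)$. The important point is that the limit does not depend on $(U,V)$.

For each path let $\Phi=(\phi_j)$, where $j$ runs over the tests on the path. Let $\cA$ be the set of $x$ such that $\Phi(x)$ has the signs prescribed by some accepting path. The union is again disjoint.

\emph{Proof of (P1).} Run the test with $(A,B,\eta)=(tA_0,tB_0,t^{-p})$. By \eqref{eq:limit}, for almost every $x$ and all large $t$, each tested polynomial has the sign of $\phi_j(x)$. So the indicator of acceptance tends to $\mathbf 1_\cA(x)$. Both $\gamma$ and $\gamma+\theta$ have densities. By dominated convergence, the two probabilities in (P1) are the limits of the corresponding probabilities of acceptance.

For large $t$ we have $\norm{\eta A}_F=t^{1-p}\norm{A_0}_F\le\sqrt n$. If $\norm\gamma_{op}\le4\sqrt n$, the matrix $(\gamma,\eta A)$ is then flat and $(\gamma+\theta,\eta A)$ is spiked. We conclude with Proposition~\ref{prop:test}, \eqref{eq:regime2} and \eqref{eq:norm}.

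\emph{Proof of (P2).} Fix a path. For each $t$, evaluate the polynomials $t^{-e_j}f_j$ at
\[
A=tA_0+U,\qquad B=tB_0+V,\qquad Y=x+AB-UV,\qquad\eta=t^{-p}.
\]
The product $UV$ cancels in $Y$, so this substitution is affine in $(x,U,V)$. The resulting family $\Phi_t(x,U,V)$ thus has cost at most $s$. By \eqref{eq:limit}, it converges coefficientwise to $\Phi(x-UV)$.

Fix $y$. By (F1), the family $(\nabla_x\inr{y,\Phi_t},\Phi_t)$ has cost at most $4s$, and it converges to $\Xi_y(x-UV)$. Now fix $x$ and take bilinear parts in $(U,V)$. By (F2), the map $(U,V)\mapsto-\Xi'_y(x)[UV]$ is a limit of maps of rank at most $8s$. Lemma~\ref{lem:cover} gives $\rank\Xi'_y(x)\le q$. Thus $\wid(\Phi)\le q$, and Theorem~\ref{theo:lower} is proved.\qed

\section{A matching algorithm and its cost: proof of Theorem~\ref{theo:upper}}
\label{sec:upper}

We run a spectral filter on block means, as in \cite{DKP,HLZ}. The scores are sketched as in \cite{DHL}, and progress is measured by the trace of a power, as in \cite{DKPP}. Some care is needed to keep the algorithm rational and coordinate-free. We describe Setting~B first.

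Let $n=180000(K+1)\le N$, and let $Z_1,\dots,Z_n$ be the means of $n$ disjoint blocks of size $\lfloor N/n\rfloor$. We apply Proposition~1 of \cite{DL} to the sample before contamination. It states that, for some $\varrho\le Cr_K$, the following holds with probability at least $1-e^{-K-1}$: for every $M\succeq0$ of trace one, at least $0.9n$ block means satisfy $\norm{M^{1/2}(Z_k-\mu)}_2\le\varrho$. We work on this event. Apply the minimax theorem to $\sum_kg_k\norm{M^{1/2}(Z_k-\mu)}_2^2$, over $g\in[0,1]^n$ with $\sum_kg_k\ge0.9n$, and then set $g_k=0$ on the contaminated blocks. This yields $g\in[0,1]^n$ with
\begin{equation}\label{eq:good}
\sum_k(1-g_k)\le0.11n,\qquad\sum_kg_k(Z_k-\mu)(Z_k-\mu)^\top\preceq n\varrho^2I .
\end{equation}
The last matrix has rank at most $n$, hence trace at most $n^2\varrho^2$. So at least $0.88n$ block means lie within $R=10\sqrt n\varrho$ of $\mu$.

\medskip\noindent\textbf{Pruning.} Define the \emph{center} of a set of block means recursively. The center of a single point is that point. Otherwise split the set into two halves and compute their centers. Keep the one around which the smaller ball suffices to cover $88\%$ of the whole set.

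If $88\%$ of a set of size at most $2^j$ lies within $R$ of $\mu$, then its center is within $(2j+1)R$ of $\mu$. Indeed, one half of the set has the same property, so by induction its center is within $(2j-1)R$ of $\mu$. The selected ball then has radius at most $2jR$, and it contains a point within $R$ of $\mu$.

We compute the center of all block means, using $\tilde\cO(nd)$ operations and comparing only squared distances. The initial weight vector $w$ is the indicator of the $0.88n$ block means nearest to it. These points have diameter $\cO(R\log n)$.

\medskip\noindent\textbf{Filtering.} For weights $w$, let $\mu_w$ be the weighted mean, $Y_k=Z_k-\mu_w$ and $B_w=\sum_kw_kY_kY_k^\top$. Decreasing the weights decreases $B_w$ in the semidefinite order. Initially $\Tr(B_w)\le Cn^3\varrho^2$. Let $p$ be the least odd integer with $p\ge\log_2n$, and put $\tau_k=Y_k^\top B_w^pY_k$. We repeat the following round $C\log^2n$ times, or until it stops, and return $\mu_w$.
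\begin{enumerate}
\item Compute numbers $\hat\tau_k\in[0.9\tau_k,1.1\tau_k]$.
\item Let $h(t)=\sum_kw_k\hat\tau_k(1-t\hat\tau_k)_+$. Stop if $h(0)=0$. Otherwise solve the piecewise linear equation $h(t^*)=h(0)/2$ by sorting the $\hat\tau_k$.
\item Let $w_k'=w_k(1-t^*\hat\tau_k)_+^2$. Stop if $\sum_kw'_k<0.66n$. Otherwise replace $w$ by $w'$.
\end{enumerate}

\noindent\textbf{Accuracy.} Call $a=\sum_kg_kw_k$ the good mass and $b=\sum_k(1-g_k)w_k$ the bad mass. We show by induction that, as long as $\norm{B_w}_{op}>48n\varrho^2$, each round removes no more good mass than bad mass. By \eqref{eq:good}, this keeps $a+b\ge0.66n$ and $b/(a+b)\le1/8$.

Write $B=B_w$, $\norm x_*^2=x^\top B^px$ and $\Psi=\Tr(B^{p+1})=\sum_kw_k\tau_k$. Let $\mu_g$ be the mean for the weights $g_kw_k$. The decomposition of the variance between the good and the bad mass gives $a\norm{\mu_g-\mu_w}_*^2\le\frac b{a+b}\Psi$. Since $B$ has rank at most $n\le2^p$, H\"older's inequality gives $\Tr(B^p)\le2\Psi/\norm B_{op}$. Hence
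\[
\sum_kg_kw_k\tau_k\le\sum_kg_k\norm{Z_k-\mu}_*^2+a\norm{\mu_g-\mu_w}_*^2\le n\varrho^2\Tr(B^p)+\frac\Psi8\le\frac\Psi6,
\]
and so $\sum_kg_kw_k\hat\tau_k\le h(0)/4$. Follow the weights $w_k(1-t\hat\tau_k)_+^2$ as $t$ goes from $0$ to $t^*$. The total mass decreases at rate $2h(t)\ge h(0)$, and the good mass at rate at most $h(0)/2$. This completes the induction.

Let $B'=B_{w'}$. In an eigenbasis of $B'$, Jensen's inequality and $B'\preceq B$ give $\Tr(B'^{p+1})\le\Tr(B'B^p)$. Moreover
\[
\Tr(B'B^p)\le\sum_kw'_k\tau_k\le\frac{h(t^*)}{0.9}\le0.62\,\Psi .
\]
After $\cO(p\log n)$ rounds we thus reach $\norm{B_w}_{op}\le48n\varrho^2$, and later rounds preserve this bound. The final weights have $a\ge0.55n$. They satisfy $a\norm{\mu_g-\mu}_2^2\le n\varrho^2$ and $a\norm{\mu_g-\mu_w}_2^2\le\norm{B_w}_{op}$. Therefore $\norm{\mu_w-\mu}_2\le11\varrho$.

\medskip\noindent\textbf{Cost.} Only step~1 remains to be described. Let $Y$ have rows $Y_k$ and let $\Delta=\diag(\sqrt{w_k})$, which step~3 updates by rational operations. Then $\tau_k$ is the squared norm of the $k$-th row of the $n\times n$ matrix
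\[
H=(YY^\top\Delta^2)^{(p-1)/2}\,YY^\top\Delta .
\]
If $L\ge D$, then $\ell=D$, and we compute the $\tau_k$ exactly, through $H$ if $K\le d$ and through $YB^p$ otherwise. If $L<D$, then $\ell=L$. In each round we draw an $n\times\ell'$ matrix $\Gamma$ of random signs, with $\ell'=\lceil C(L+\log n)\rceil$. We take for $\hat\tau_k$ the squared norm of the $k$-th row of $H\Gamma$, divided by $\ell'$. By \cite{Achlioptas}, each $\hat\tau_k$ is outside $[0.9\tau_k,1.1\tau_k]$ with probability at most $2e^{-c\ell'}$. So all estimates are correct with probability at least $1-e^{-L-2}$.

In all cases a round costs $\tilde\cO(\MM(K,d,\ell))$. All tested values and divisors are functions of the inner products of the data, so the algorithm is coordinate-free.

In Setting~A we run the same procedure on the points $\Pi Z_k$ and return the weighted mean of the $Z_k$. If $L\ge D$, we compute these points first. If $L<D$, we never compute them. Each multiplication by $YY^\top$ then involves two more factors, $\Pi$ and $\Pi^\top$. The pruning is applied to the points $(\Gamma_0^\top\Pi)Z_k$, where $\Gamma_0$ is a $d\times\ell'$ matrix of random signs. With probability at least $1-e^{-L-2}$, this preserves all distances among $\Pi\mu$ and the $\Pi Z_k$ up to a common scale and a factor $2$, which only changes the constant in the diameter. The extra cost is $\tilde\cO(\MM(K+d,d,\ell))$. The probabilities of failure add up to less than $e^{-L}$.\qed

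\section{Deterministic algorithms and algorithms based on inner products}
\label{sec:further}

The nearly linear time algorithms of \cite{CDG,DL,DHL} are all randomized. Our next result shows that, in our two settings and if $\omega>2$, randomness is needed even at constant confidence. The link between robustness and high confidence that it uses was established in greater generality by Cherapanamjeri and Lee \cite{CL}.

\begin{Theorem}\label{theo:det}
Let $d\asymp J\asymp N$ with $J\le cN$, and let $C\le\kappa\le N^{o(1)}$. In both settings, the optimal running time of a deterministic algorithm which is $\kappa$-accurate at $(2J,1)$ is $N^{\omega+o(1)}$. A randomized algorithm achieves the same guarantee in time $\tilde\cO(N^2)$.
\end{Theorem}

\begin{proof}
The upper bounds follow from Theorem~\ref{theo:upper}, with $L=2J$ and with $L=1$. For the lower bound, fix a distribution, and fix $\Pi$ in Setting~A. Let $\mathcal F$ be the semialgebraic set of samples on which the error exceeds $\kappa r_{2J}$. If $\mathcal F$ is not empty, let $\delta_H$ be the Hamming distance from the uncontaminated sample to $\mathcal F$. Accuracy at $(2J,1)$ gives $\bP[\delta_H>2J]\ge1/2$. The bounded difference inequality \cite{McDiarmid}, applied to both tails, gives
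\[
\bP[\delta_H\le J]\;\bP[\delta_H\ge2J]\le e^{-J^2/N}.
\]
So the algorithm is $2\kappa$-accurate at $(J,L)$ with $L=\lfloor J^2/N\rfloor-1\asymp N$, and Theorem~\ref{theo:lower} applies.
\end{proof}

We finally return to the term $uKd$ in Theorem~\ref{theo:DL}. An \emph{inner product algorithm} adaptively asks for inner products between linear combinations of the data, and returns such a linear combination. The coefficients are arbitrary measurable functions of the seed and of the previous answers.

\begin{Theorem}\label{theo:inner}
Let $K\le d$ and $LK\ge C_1\kappa^5N$. An inner product algorithm which is $\kappa$-accurate at $(J,L)$ asks for at least $cLK/\kappa^5$ inner products.
\end{Theorem}

\begin{proof}
We use the construction of Setting~B, in which $L_0=L$ and \eqref{eq:regime} holds. The test asks for one more inner product than the algorithm; let $q$ be the total. Each of them is an affine function of $x\in E$, and the resulting acceptance set $\cA$ satisfies (P1) by the same proof. We may assume that $q\le\dim E$. After orthonormalization, the test reads $t_j=\inr{a_j,x}$ for orthonormal $a_1,\dots,a_q$, each determined by the seed and the previous answers. Given $\theta$, the likelihood ratio of $(t_j)$ under $x=\gamma+\theta$ with respect to $x=\gamma$ is
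\[
\exp\sum_{j\le q}\Big(t_j\inr{a_j,\theta}-\tfrac12\inr{a_j,\theta}^2\Big).
\]
By Jensen's inequality, its average over $\theta$ is at least $e^{-\sigma^2q/2}$. Hence \eqref{eq:q} holds.
\end{proof}

If each inner product costs $d$ operations, the running time $\tilde\cO(Nd+LKd)$ given by Theorem~\ref{theo:DL} therefore cannot be improved by such algorithms, beyond logarithmic factors, for any $L\le K\le d$.

\end{document}
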